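\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Minimal hypersurfaces of index one]{Polynomials and minimal hypersurfaces of index one in complex, quaternionic and octonionic projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Closed two-sided minimal hypersurfaces of Morse index one are classified in $\mathbb{C}P^{n}$, $\mathbb{H}P^{n}$ and the Cayley plane: they are the minimal tubes around projective subspaces. As a consequence the min-max width and the least volume of a closed embedded minimal hypersurface are found for all these spaces.
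\end{abstract}

\maketitle

\section{Introduction}

Let $f(t)=a\cos^{2}t+b\sin t\cos t+c\sin^{2}t$ be a real trigonometric polynomial of order one in the variable $2t$. For such a polynomial the Riesz interpolation formula has only two terms,
\begin{equation}\label{riesz}
f'(0)=f(\pi/4)-f(-\pi/4),
\end{equation}
and if $f\geq 0$ one has the pointwise inequality of Bernstein type
\begin{equation}\label{bern}
f'(0)^{2}\leq 4f(0)f(\pi/2).
\end{equation}

I.~Pesenson \cite{Pes} carried the Riesz formula and the Bernstein inequality over to a compact homogeneous manifold equivariantly embedded into Euclidean space. His idea is to work with the first-order generators $D_{j}$ of the group of motions in place of a second-order operator. Along the orbits of these generators, polynomials of the ambient space become trigonometric sums. Such generators and orbits also appear below, in a problem about another second-order operator, the Jacobi operator of a minimal hypersurface.

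In a closed manifold of positive Ricci curvature every closed two-sided minimal hypersurface has Morse index at least one. Those of index exactly one are the hypersurfaces produced by the min-max method, and it is a basic problem to find them in the compact symmetric spaces of rank one. In spheres they are the equators, by J.~Simons \cite{S}. In real projective spaces they were classified by M.~do Carmo, M.~Ritor\'e and A.~Ros \cite{CRR}, and C.~Viana \cite{V} extended this work to stable hypersurfaces of constant mean curvature.

Less is known in the other projective spaces. H.~B.~Lawson \cite{L2} characterized the minimal tubes around projective subspaces of $\mathbb{C}P^{n}$ and $\mathbb{H}P^{n}$ by a pointwise bound on the second fundamental form. Stable currents in $\mathbb{C}P^{n}$ were described by Lawson and Simons \cite{LS}. L.~Ambrozio, A.~Carlotto and B.~Sharp \cite{ACS} bounded the index from below by a multiple of the first Betti number. For the width of projective spaces of small dimension see A.~Ram\'{\i}rez-Luna \cite{RL}, and for recent work on the isoperimetric problem in the non-compact dual spaces see D.~Kalaj \cite{Ka}. To our knowledge the index one problem has remained open in these projective spaces. We solve it for all of them, allowing the singularities which may occur in min-max theory.

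Let us recall the standard embedding of a projective space; the algebraic facts which we use can be found in \cite{FK}, Ch.~II--V, and \cite{H}, Ch.~14. Let $\K$ be $\mathbb{C}$, $\mathbb{H}$ or $\mathbb{O}$ and let $d=\dim_{\mathbb{R}}\K$. We assume $n\geq 2$, and $n=2$ if $\K=\mathbb{O}$. Matrices of size $n+1$ over $\K$, with indices $0,\dots,n$, carry the scalar product $\langle X,Y\rangle=\re\tr(X^{*}Y)$. The Hermitian matrices form a Jordan algebra $\J$ with the product $X\circ Y=\frac12(XY+YX)$, and
$$
M=\K P^{n}=\{P\in\J:\ P^{2}=P,\ \tr P=1\}.
$$
We give $M$ the metric $g=\frac12\langle\cdot,\cdot\rangle$. Its sectional curvature lies between $1$ and $4$, and its Ricci curvature is the constant
$$
\varrho=d(n-1)+4(d-1).
$$
The identity component $G$ of the automorphism group of $\J$ acts by isometries and is transitive on unit tangent vectors of $M$. Its Lie algebra $\mathfrak{g}$ consists of the derivations of $\J$. Polynomials of degree one on $M$ are the functions $\langle X,P\rangle$, $X\in\J$. We put $m=dn-1$ and write $|\Sigma|$ for the volume of $\Sigma$.

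\begin{dfn}\label{closed}
A closed minimal hypersurface $\Sigma$ in $M$ is one of the following:

1) a two-sided minimal immersion of a compact $m$-manifold without boundary;

2) a smooth embedded minimal hypersurface whose singular set $\overline{\Sigma}\setminus\Sigma$ has zero $(m-2)$-dimensional Hausdorff measure, and whose volume in any ball of radius $r$ is at most $Cr^{m}$.
\end{dfn}

In the second case $\Sigma$ is automatically two-sided, because it is properly embedded in the simply connected complement of the singular set. Let $\nu$ be a unit normal and let $Au=\nabla_{u}\nu$ be the shape operator, where $\nabla$ is the connection of $M$. The Jacobi operator and its bilinear form are
$$
L=\Delta+|A|^{2}+\varrho,\qquad
B(f,h)=\int_{\Sigma}\left((|A|^{2}+\varrho)fh-g(\operatorname{grad}f,\operatorname{grad}h)\right),
$$
where $\Delta=\dv\operatorname{grad}$ on $\Sigma$. Thus $-B(f,f)$ is the second variation of volume. For matrix functions $B(F,H)$ denotes the sum of the values of $B$ on corresponding real components.

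\begin{dfn}
The index of $\Sigma$ is the largest dimension of a space of compactly supported Lipschitz functions on $\Sigma$ on which $B$ is positive definite.
\end{dfn}

\begin{dfn}
For $0\leq k\leq n-1$ put $p=d(k+1)-1$, $q=d(n-k)-1$ and
$$
T_{k}=\left\{P\in M:\ P_{00}+\dots+P_{kk}=\frac{p}{p+q}\right\}.
$$
This is the minimal tube, of radius $\arctan\sqrt{q/p}$, around $\K P^{k}$.
\end{dfn}

The tube $T_{0}$ is a geodesic sphere, and $T_{k}$ is congruent to $T_{n-1-k}$.

Let $\mathbf{W}(M)$ be the Almgren--Pitts width of $M$, that is, the infimum over all sweepouts of $M$ of the volume of the largest slice. The next statement is the main theorem of X.~Zhou \cite{Z} on manifolds of positive Ricci curvature. Its non-orientable alternative is omitted, since it cannot occur in $M$.

\begin{lem}\label{zhou}
Consider the connected embedded minimal hypersurfaces of $M$ which are stationary as varifolds and whose singular set has Hausdorff dimension at most $m-7$. The least volume in this class equals $\mathbf{W}(M)$, and it is attained by a hypersurface of index one.
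\end{lem}

By the monotonicity formula these hypersurfaces satisfy Definition \ref{closed}. We can now state the results of the paper.

\begin{thm}\label{main}
For a closed minimal hypersurface $\Sigma$ in $\mathbb{C}P^{n}$, $\mathbb{H}P^{n}$ or $\mathbb{O}P^{2}$ the following conditions are equivalent:

1) $\Sigma$ has index one;

2) $\Sigma$ is embedded and its closure is congruent to one of the tubes $T_{k}$.
\end{thm}

\begin{thm}\label{width}
Let $k=\lfloor (n-1)/2\rfloor$, $p=d(k+1)-1$, $q=d(n-k)-1$. Then
\begin{equation}\label{W}
\mathbf{W}(M)=|T_{k}|=
\frac{2\,\Gamma\left(\frac{p+q+2}{2}\right)}{\Gamma\left(\frac{p+1}{2}\right)\Gamma\left(\frac{q+1}{2}\right)}\,
\frac{p^{p/2}q^{q/2}}{(p+q)^{(p+q)/2}}\,|M|.
\end{equation}
Every compact embedded minimal hypersurface of $M$ without boundary has at least this volume.
\end{thm}

For example, $\mathbf{W}(\mathbb{C}P^{2})=3\sqrt{3}\,\pi^{2}/8$ and $\mathbf{W}(\mathbb{C}P^{3})=\pi^{3}/4$. For odd $n$ the extremal tube lifts to the smallest minimal Clifford hypersurface of $\mathbb{R}P^{d(n+1)-1}$, so that (\ref{W}) is the value suggested by the real case. For even $n$ the comparison with the real case is not sharp, and for the Cayley plane there is no lift.

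In Section 2 we compute the action of $L$ on normal derivatives of polynomials of degree one. The result contains the unknown operator $A$, and we remove it by means of the generators $D_{j}$. In Section 3 we prove the two inequalities
$$
\int_{\Sigma}|A|^{2}\geq d(n-1)|\Sigma|,\qquad \int_{\Sigma}|A|^{2}\leq d(n-1)|\Sigma|
$$
for a hypersurface of index one. In Section 4 we study the case of equality and prove both theorems.

Several ingredients come from earlier work. The variation fields given by gradients of polynomials of degree one are those of \cite{LS}. The device of correcting a family of vector test functions by a linear map, in order to satisfy the orthogonality conditions, is taken from \cite{CRR}. The first of the two inequalities rests on a formula of P.~Walczak \cite{W}. For $\K=\mathbb{C}$ it is the classical integral formula for the structure vector field, whose case of equality was studied by M.~Okumura \cite{O}. The new step is the second inequality. We do not treat non-zero constant mean curvature, and so we do not solve the isoperimetric problem in these spaces.

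\section{Polynomials and the Jacobi operator on projective spaces}

All statements of this section are local and hold on any minimal hypersurface $\Sigma$ with a unit normal. We regard the position $P$, the normal $\nu$ and
$$
Q=\nu^{2}-P
$$
as functions on $\Sigma$ with values in $\J$.

To verify an invariant identity at a point we may move this point by $G$ to the standard position, in which $P=E_{00}$, $\nu=E_{01}+E_{10}$ and $Q=E_{11}$. The tangent vectors of $M$ at $P$ and their products are then
\begin{equation}\label{prod}
[v]=\begin{pmatrix}0&v^{*}\\ v&0\end{pmatrix},\qquad
[v]\circ[w]=\begin{pmatrix}\re v^{*}w&0\\ 0&\frac12(vw^{*}+wv^{*})\end{pmatrix},
\end{equation}
where $v,w\in\K^{n}$, and $g([v],[w])=\re v^{*}w$. The normal space of $M$ in $\J$ is $\mathbb{R}P\oplus\J_{0}$, where $\J_{0}=\{Y: P\circ Y=0\}$ is the lower right block. For $Y\in\J_{0}$ we have $2Y\circ[v]=[Yv]$. Differentiating $P^{2}=P$ twice one finds the second fundamental form of $M$ in $\J$:
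\begin{equation}\label{II}
\mathrm{II}(u,w)=2u\circ w-4g(u,w)P.
\end{equation}

The tangent bundle of $\Sigma$ is an orthogonal sum $\V\oplus\HH$, where $\V$ consists of the vectors $\xi$ with $\xi\circ\nu=0$. In the standard position
$$
\V=\{[(a,0,\dots,0)]:\ \re a=0\},\qquad \HH=\{[v]:\ v_{1}=0\}.
$$
The dimensions of these spaces are $d-1$ and $d(n-1)$. For unit vectors $\xi\in\V$ and $e\in\HH$ formula (\ref{prod}) gives
\begin{equation}\label{rules}
P\circ\nu=Q\circ\nu=\tfrac12\nu,\qquad \xi^{2}=P+Q,\qquad 4e\circ(e\circ\nu)=\nu.
\end{equation}

\begin{lem}\label{lap}
Let $u_{1},\dots,u_{m}$ be an orthonormal frame of $\Sigma$ and $S=\sum u_{i}\circ Au_{i}$. Then $S\in\J_{0}$ and
\begin{equation}\label{DP}
\Delta P=2dI-2d(n+1)P-2(Q-P),
\end{equation}
\begin{equation}\label{Lnu}
L\nu=4(d-1)\nu+4S.
\end{equation}
\end{lem}

\begin{proof}
By (\ref{prod}) the matrix $S$ is normal to $M$, and its component along $P$ is $\tr A=0$. The trace of (\ref{II}) over the tangent space of $M$ is $2dI-2d(n+1)P$, and $\mathrm{II}(\nu,\nu)=2(Q-P)$. Since $\Sigma$ is minimal, (\ref{DP}) follows.

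The derivative of $\nu$ in $\J$ along a tangent vector $u$ of $\Sigma$ is
\begin{equation}\label{dnu}
\partial_{u}\nu=Au+2u\circ\nu.
\end{equation}
Choose the frame to be parallel on $\Sigma$ at the given point, so that $\sum\partial_{u_{i}}u_{i}=\Delta P$ there. As $M$ is Einstein and $\tr A=0$, the Codazzi equation gives $\dv A=0$. Hence
$$
\sum\partial_{u_{i}}(Au_{i})=-|A|^{2}\nu+2S.
$$
By (\ref{rules}) and (\ref{DP}) we have $(\Delta P)\circ\nu=-d(n-1)\nu$, and therefore
$$
\sum\partial_{u_{i}}(2u_{i}\circ\nu)=2(\Delta P)\circ\nu+2S+4\sum u_{i}\circ(u_{i}\circ\nu)=-d(n-1)\nu+2S.
$$
Adding the last two formulas we obtain (\ref{Lnu}).
\end{proof}

We now bring in the generators of the group. At each point of $\Sigma$ consider the operator
$$
\Omega X=4\left(\nu\circ(P\circ X)-P\circ(\nu\circ X)\right),\qquad X\in\J.
$$
A commutator of two multiplications in a Jordan algebra is a derivation, so $\Omega\in\mathfrak{g}$. We have
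\begin{equation}\label{Om}
\Omega P=\nu,\qquad \Omega\nu=2(Q-P),\qquad \Omega Y=-2\nu\circ Y,\quad Y\in\J_{0}.
\end{equation}
In particular the normal geodesic is the orbit
\begin{equation}\label{orbit}
e^{t\Omega}P=\cos^{2}t\,P+\sin t\cos t\,\nu+\sin^{2}t\,Q.
\end{equation}
On it every polynomial of degree one is a trigonometric polynomial of the kind considered in (\ref{riesz}), with $P,\nu,Q$ playing the roles of $f(0),f'(0),f(\pi/2)$.

\begin{lem}\label{gen}
There are a basis $D_{1},\dots,D_{s}$ of $\mathfrak{g}$ and functions $\kappa_{j}=g(D_{j}P,\nu)$ such that $\Omega=\sum\kappa_{j}D_{j}$ and $L\kappa_{j}=0$. Moreover,
\begin{equation}\label{key}
\nu\circ L\nu+\frac12\sum_{j}\kappa_{j}D_{j}(L\nu)=8(d-1)Q.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathfrak{g}=\mathfrak{k}\oplus\mathfrak{p}$ be the decomposition of the symmetric space $M$ at $P$. Normalize the invariant scalar product of $\mathfrak{g}$ so that $D\mapsto DP$ is an isometry of $\mathfrak{p}$ onto the tangent space, and let $D_{j}$ be an orthonormal basis. The symmetry of $M$ at $P$ is an automorphism of $\J$ which fixes $P$ and changes the sign of $\nu$. It changes the sign of $\Omega$, so $\Omega\in\mathfrak{p}$. Consequently the scalar product of $D_{j}$ and $\Omega$ is $g(D_{j}P,\Omega P)=\kappa_{j}$.

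Each $\kappa_{j}$ is the normal component of a Killing field, whence $L\kappa_{j}=0$. Finally, (\ref{Lnu}) and (\ref{Om}) give
$$
\nu\circ L\nu=4(d-1)(P+Q)+4\nu\circ S,\qquad
\tfrac12\Omega(L\nu)=4(d-1)(Q-P)-4\nu\circ S,
$$
and the sum of these identities is (\ref{key}).
\end{proof}

We will multiply $\nu$ by constant matrices, which needs some care over the octonions. Put $\mathbb{F}=\K$ if $\K=\mathbb{C}$ or $\mathbb{H}$, and $\mathbb{F}=\mathbb{C}\subset\mathbb{O}$ if $\K=\mathbb{O}$. A product of matrices is associative if all factors but one have entries in $\mathbb{F}$. For three arbitrary matrices $\re\tr(XYZ)$ does not depend on the brackets and is invariant under cyclic permutations.

Call a matrix $K$ \textit{admissible} if $K=K_{1}K_{2}$, where $K_{1},K_{2}$ are Hermitian with entries in $\mathbb{F}$. The next lemma is a matrix counterpart of (\ref{bern}).

\begin{lem}\label{matrix}
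Let $K$ be admissible and $\theta=\langle KP+PK^{*},\nu\rangle$. Then $KP+PK^{*}$ is orthogonal to $\J_{0}$, and
\begin{equation}\label{theta}
\theta^{2}\leq 4\langle KK^{*},Q\rangle.
\end{equation}
\end{lem}

\begin{proof}
Write $K=K_{+}+K_{-}$, where $K_{+}=K_{1}\circ K_{2}$ and $K_{-}=\frac12[K_{1},K_{2}]$. The operator
$$
DX=[K_{-},X]=2\left(K_{1}\circ(K_{2}\circ X)-K_{2}\circ(K_{1}\circ X)\right)
$$
is a derivation, so $DP$ is tangent to $M$. Since $KP+PK^{*}=2K_{+}\circ P+DP$, the first assertion follows.

Put $TX=K^{*}X+XK=2K_{+}\circ X-DX$. Because $D$ is skew-symmetric,
$$
\langle D(\nu^{2}),\nu\rangle=2\langle D\nu,\nu^{2}\rangle=-2\langle\nu,D(\nu^{2})\rangle,
$$
so this number vanishes and $\langle DP,\nu\rangle=-\langle DQ,\nu\rangle$. Together with (\ref{rules}) this shows that $\theta=\langle TQ,\nu\rangle$.

The operator $T$ is the sum of a multiplication and a derivation. Hence the operators $e^{tT}$ are automorphisms of the cone of squares in $\J$ and permute its extreme rays, which are the rays through the points of $M$. It follows that $|e^{tT}Q|^{2}=(\tr e^{tT}Q)^{2}$. The coefficients of $t$ and $t^{2}$ in this identity give
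$$
\langle TQ,Q\rangle=\tr TQ,\qquad |TQ|^{2}-\langle TQ,Q\rangle^{2}=\langle T^{2}Q,I-Q\rangle.
$$
Here $T^{2}Q=(K^{*})^{2}Q+QK^{2}+2K^{*}QK$. The sum of the first two terms is orthogonal to $I-Q$, since $Q^{2}=Q$. Thus
$$
|TQ|^{2}-\langle TQ,Q\rangle^{2}=2\langle KK^{*},Q\rangle-2\langle K^{*}QK,Q\rangle.
$$
The maps $X\mapsto K_{i}XK_{i}=2K_{i}\circ(K_{i}\circ X)-K_{i}^{2}\circ X$ are quadratic representations and preserve the cone of squares. As this cone is self-dual, $\langle K^{*}QK,Q\rangle\geq0$. The matrices $Q$ and $\nu/\sqrt2$ are orthonormal, so the Bessel inequality yields $\theta^{2}/2\leq 2\langle KK^{*},Q\rangle$.
\end{proof}

The last lemma of this section is a divergence identity. Let $\xi_{1},\dots,\xi_{d-1}$ be a local orthonormal frame of $\V$. If $\xi_{j}=[(a_{j},0,\dots,0)]$ in the standard position, define $J_{j}[v]=[va_{j}]$ on $\HH$. These operators are skew-symmetric and orthogonal, and $J_{i}J_{j}=-J_{j}J_{i}$ for $i\neq j$. Let $A_{\V}$, $A_{\HH}$ be the diagonal blocks of $A$, let $b_{j}$ be the $\HH$-component of $A\xi_{j}$, and put $|b|^{2}=\sum|b_{j}|^{2}$. Then
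$$
|A|^{2}=|A_{\V}|^{2}+2|b|^{2}+|A_{\HH}|^{2}.
$$

\begin{lem}\label{div}
The vector field $W=\sum(\nabla_{\xi_{j}}\xi_{j})_{\HH}$ does not depend on the frame, equals $\sum J_{j}b_{j}$, and satisfies
\begin{equation}\label{walczak}
\dv W+(d-1)\left(|A|^{2}-d(n-1)\right)=R,
\end{equation}
where
\begin{multline*}
R=\left((d-1)|A_{\V}|^{2}-(\tr A_{\V})^{2}\right)+|b|^{2}\\
+2\left((d-1)|b|^{2}-|W|^{2}\right)+\frac12\sum_{j}\left|[J_{j},A_{\HH}]\right|^{2}.
\end{multline*}
Each of the four terms of $R$ is non-negative.
\end{lem}

\begin{proof}
Differentiate $\xi_{j}\circ\nu=0$ along a tangent vector $u$. The component normal to $M$ is $(\nabla_{u}\xi_{j})\circ\nu+\xi_{j}\circ Au=0$. By (\ref{prod}) its entries with indices $(i,1)$, $i\geq2$, give
\begin{equation}\label{dxi}
(\nabla_{u}\xi_{j})_{\HH}=J_{j}(Au)_{\HH}.
\end{equation}
Hence $W=\sum J_{j}b_{j}$. This is the mean curvature vector of the distribution $\V$, so it is independent of the frame.

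Let $e_{\alpha}$ be an orthonormal frame of $\HH$ and $W'=\sum(\nabla_{e_{\alpha}}e_{\alpha})_{\V}$. Walczak's formula \cite{W}, valid for any two complementary orthogonal distributions on a Riemannian manifold, reads
\begin{multline*}
\dv(W+W')=\sum_{j,\alpha}\sec_{\Sigma}(\xi_{j},e_{\alpha})-|W|^{2}-|W'|^{2}\\
+\sum_{i,j}g\left((\nabla_{\xi_{i}}\xi_{j})_{\HH},(\nabla_{\xi_{j}}\xi_{i})_{\HH}\right)
+\sum_{\alpha,\beta}g\left((\nabla_{e_{\alpha}}e_{\beta})_{\V},(\nabla_{e_{\beta}}e_{\alpha})_{\V}\right).
\end{multline*}
By (\ref{II}) the sectional curvature of $M$ on the plane of $\xi_{j}$ and $e_{\alpha}$ is $1$. By the Gauss equation and $\tr A_{\HH}=-\tr A_{\V}$, the first sum is
$$
(d-1)d(n-1)-(\tr A_{\V})^{2}-|b|^{2}.
$$
For $i\neq j$ we have $g(J_{j}b_{i},J_{i}b_{j})=-g(J_{i}b_{i},J_{j}b_{j})$, so the second sum is $2|b|^{2}-|W|^{2}$. By (\ref{dxi}), $g(\nabla_{e_{\alpha}}e_{\beta},\xi_{j})=-g(J_{j}A_{\HH}e_{\alpha},e_{\beta})$. Therefore $W'=0$, and the third sum is
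$$
\sum_{j}\tr\left((J_{j}A_{\HH})^{2}\right)=-(d-1)|A_{\HH}|^{2}+\frac12\sum_{j}\left|[J_{j},A_{\HH}]\right|^{2}.
$$
This proves (\ref{walczak}). The first and third terms of $R$ are non-negative by the Cauchy--Schwarz inequality.
\end{proof}

\section{Two integral inequalities on hypersurfaces of index one}

In this section $\Sigma$ is a closed minimal hypersurface of index one. Let $\mathcal{F}$ be the space of bounded smooth functions on $\Sigma$ with gradient in $L_{2}(\Sigma)$. We first check that the singular set can be ignored.

\begin{lem}\label{cut}
The hypersurface $\Sigma$ has the following properties:

1) it is connected and $|A|\in L_{2}(\Sigma)$;

2) $B$ is not positive definite on any plane in $\mathcal{F}$; in particular, if $f\in\mathcal{F}$ and $B(f,1)=0$, then $B(f,f)\leq0$;

3) if $Y$ is a smooth tangent field with $|Y|\in L_{2}(\Sigma)$ and $\dv Y\in L_{1}(\Sigma)$, then $\int_{\Sigma}\dv Y=0$.
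\end{lem}

\begin{proof}
Cover the singular set by finitely many balls centered on it, with radii $r_{i}$ such that $\sum r_{i}^{m-2}<1/l$. For each ball take a $1/r_{i}$-Lipschitz function with values in $[0,1]$ which vanishes on it and equals $1$ outside the doubled ball. Let $\chi_{l}$ be the minimum of these functions, and let $\chi_{l}=1$ if $\Sigma$ is compact. The functions $\chi_{l}$ have compact support in $\Sigma$ and eventually equal $1$ on every compact subset. By the volume bound, $\int_{\Sigma}|\operatorname{grad}\chi_{l}|^{2}\to0$. This gives 3).

Since $\varrho>0$, the restriction $h$ of $\chi_{l}$ to any component satisfies $B(h,h)>0$ for large $l$. So there is only one component. Fix such an $h$. The form $B$ is non-positive on compactly supported functions which are $B$-orthogonal to $h$, and hence
$$
B(\chi_{l},\chi_{l})\leq B(\chi_{l},h)^{2}/B(h,h).
$$
The right side is eventually constant, and Fatou's lemma shows that $|A|\in L_{2}(\Sigma)$.

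It now follows that $B(\chi_{l}f_{1},\chi_{l}f_{2})\to B(f_{1},f_{2})$ for $f_{1},f_{2}\in\mathcal{F}$. Together with $B(1,1)>0$ this implies 2).
\end{proof}

By (\ref{dnu}) and Lemmas \ref{lap} and \ref{gen}, the functions $\kappa_{j}$ and the components of $P$ and $\nu$ belong to $\mathcal{F}$ and have integrable Laplacians. So $B(f,h)=\int_{\Sigma}fLh$ for any two of these functions. Also $|W|\in L_{2}(\Sigma)$ and $\dv W\in L_{1}(\Sigma)$. Integrating (\ref{walczak}) we obtain the first inequality.

\begin{thm}\label{lower}
One has
$$
\int_{\Sigma}|A|^{2}\geq d(n-1)|\Sigma|,
$$
and equality holds only if $R$ vanishes identically.
\end{thm}

The opposite inequality requires two more lemmas.

\begin{lem}\label{test}
For every constant admissible matrix $K$,
\begin{equation}\label{t1}
B(\nu K,\nu K)=8(d-1)\int_{\Sigma}\langle KK^{*},Q\rangle,
\end{equation}
\begin{equation}\label{t2}
B(P+\nu K,P+\nu K)\geq\int_{\Sigma}\left(|A|^{2}-d(n-1)\right).
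\end{equation}
\end{lem}

\begin{proof}
Since $L\kappa_{j}=0$, we have $\int_{\Sigma}\kappa_{j}L\nu=0$. The operators $D_{j}$ are constant, so (\ref{key}) gives
$$
\int_{\Sigma}\nu\circ L\nu=8(d-1)\int_{\Sigma}Q.
$$
By the rules for products stated before Lemma \ref{matrix},
$$
\langle\nu K,(L\nu)K\rangle=\re\tr\left(((L\nu)KK^{*})\nu\right)=\langle KK^{*},\nu\circ L\nu\rangle,
$$
and (\ref{t1}) follows.

Next, $|P|^{2}=1$ and $\sum|\partial_{u_{i}}P|^{2}=2m$, whence
$$
B(P,P)=\int_{\Sigma}\left(|A|^{2}-d(n-1)+2(d-1)\right).
$$
By (\ref{Lnu}) and the first assertion of Lemma \ref{matrix},
$$
2B(P,\nu K)=\int_{\Sigma}\langle KP+PK^{*},L\nu\rangle=4(d-1)\int_{\Sigma}\theta.
$$
Thus the difference between the two sides of (\ref{t2}) equals
$$
2(d-1)\int_{\Sigma}\left(1+2\theta+4\langle KK^{*},Q\rangle\right).
$$
By (\ref{theta}) the integrand is at least $(1+\theta)^{2}$.
\end{proof}

\begin{lem}\label{cone}
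For every $C\in M$ one has $\int_{\Sigma}\langle C,Q\rangle>0$.
\end{lem}

\begin{proof}
In the standard position $\langle C,Q\rangle=C_{11}=\sum_{i}|C_{1i}|^{2}\geq0$. Suppose that this function vanishes identically. Then $C$ is orthogonal to $\nu$ and to $\V$ at every point. We will show that $B$ is positive definite on the span of $1$ and $t=\langle C,P\rangle$.

The gradient of $t$ on $M$ lies in $\HH$ and has squared length $4\sum_{i\geq1}|C_{i0}|^{2}$. Put $N=d(n+1)-1$. From $C^{2}=C$ and (\ref{DP}) we get
$$
|\operatorname{grad}t|^{2}=4t(1-t),\qquad \Delta t=2d-2Nt.
$$
Integrating $\Delta t$ and $\Delta(t^{2})$, we find the mean $\mu$ and the variance $\sigma^{2}$ of $t$ on $\Sigma$:
$$
\mu=\frac{d}{N},\qquad \sigma^{2}=\frac{2\mu(1-\mu)}{N+2}>0,\qquad
\frac{1}{|\Sigma|}\int_{\Sigma}|\operatorname{grad}t|^{2}=2N\sigma^{2}.
$$
Differentiating $\langle C,\xi_{j}\rangle=0$ along $\xi_{j}$ and using $\mathrm{II}(\xi_{j},\xi_{j})=2(Q-P)$, we obtain $\langle C,\nabla_{\xi_{j}}\xi_{j}\rangle=2t$. Hence $\partial_{W}t=2(d-1)t$.

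Let $f=t-\mu+\delta$ with $\delta\in\mathbb{R}$. Multiply (\ref{walczak}) by $f^{2}$ and integrate. Since $R\geq 0$,
$$
\int_{\Sigma}\left(|A|^{2}-d(n-1)\right)f^{2}\geq\frac{1}{d-1}\int_{\Sigma}\partial_{W}(f^{2})=4\int_{\Sigma}tf=4(\sigma^{2}+\mu\delta)|\Sigma|.
$$
As $\varrho+d(n-1)=2(N-1)$, this gives
$$
\frac{B(f,f)}{|\Sigma|}\geq 2\sigma^{2}+4\mu\delta+2(N-1)\delta^{2}\geq 2\left(\sigma^{2}-\frac{\mu^{2}}{N-1}\right).
$$
The last expression is positive, because $N>2d$ and $N\geq5$ imply
$$
\frac{\sigma^{2}}{\mu^{2}}=\frac{2(N-d)}{d(N+2)}>\frac{2}{N+2}>\frac{1}{N-1}.
$$
Since also $B(1,1)>0$, we have a contradiction with Lemma \ref{cut}.
\end{proof}

\begin{thm}\label{upper}
One has
$$
\int_{\Sigma}|A|^{2}\leq d(n-1)|\Sigma|.
$$
\end{thm}

\begin{proof}
Consider the two elements
$$
X=\int_{\Sigma}(|A|^{2}+\varrho)P,\qquad Y=\int_{\Sigma}(|A|^{2}+\varrho)\nu
$$
of $\J$. Moving $\Sigma$ by an element of $G$ we may assume that $Y$ is real and diagonal.

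We may also assume that $X$ has entries in $\mathbb{F}$. Only the case $\K=\mathbb{O}$ needs an explanation. The subgroup of $G$ which fixes all diagonal matrices is $\mathrm{Spin}(8)$, and it acts on the three off-diagonal entries by its three eight-dimensional representations. It is transitive on the product of the unit spheres in two of them, so two entries of $X$ can be made real. The group $G_{2}$ of automorphisms of $\mathbb{O}$, which is transitive on imaginary units, then moves the third entry into $\mathbb{C}$.

The matrix $Y$ is invertible. Indeed, if $Y_{ii}=0$, then all components of $\nu E_{ii}$ are $B$-orthogonal to $1$, and $B(\nu E_{ii},\nu E_{ii})\leq0$ by Lemma \ref{cut}. This contradicts (\ref{t1}) and Lemma \ref{cone}.

The matrix $K=-Y^{-1}X$ is admissible, and
$$
\int_{\Sigma}(|A|^{2}+\varrho)(P+\nu K)=X+YK=0.
$$
So all components of $P+\nu K$ are $B$-orthogonal to $1$. By Lemma \ref{cut} the left side of (\ref{t2}) is non-positive, which proves the theorem.
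\end{proof}

\section{Relations between the index, the tubes $T_{k}$ and the width}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\Sigma$ has index one. By Theorems \ref{lower} and \ref{upper} we have $R=0$. Hence $b=0$, $W=0$, the block $A_{\V}$ is scalar, and $A_{\HH}$ commutes with all $J_{j}$. Formula (\ref{walczak}) now shows that
\begin{equation}\label{const}
|A|^{2}=d(n-1)
\end{equation}
at every point.

Let $\K=\mathbb{C}$ or $\mathbb{H}$. Let $\widetilde{\Sigma}$ be the pull-back of $\Sigma$ under the Hopf fibration $x\mapsto xx^{*}$ of the unit sphere in $\K^{n+1}$. It is a connected hypersurface of dimension $\ell=d(n+1)-2$. If $\widetilde{\nu}$ is its unit normal, then its shape operator $\widetilde{A}$ sends the vertical vector $xa$, $\re a=0$, to the horizontal vector $\widetilde{\nu}a$. The horizontal block of $\widetilde{A}$ is $A$. Therefore $\widetilde{\Sigma}$ is minimal and
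$$
|\widetilde{A}|^{2}=|A|^{2}+2(d-1)=\ell.
$$
The local rigidity theorem of Chern, do Carmo and Kobayashi \cite{CCK} and Lawson \cite{L1} says that a connected minimal hypersurface of $S^{\ell+1}$ with $|\widetilde{A}|^{2}=\ell$ is contained in a Clifford hypersurface
\begin{equation}\label{cliff}
S^{p}\left(\sqrt{p/\ell}\right)\times S^{q}\left(\sqrt{q/\ell}\right),\qquad p+q=\ell,\quad p,q\geq1.
\end{equation}
The fields $x\mapsto xa$ are tangent to an open part of (\ref{cliff}), and by analyticity to all of it. So the connected group of unit scalars preserves (\ref{cliff}) and the linear span of each factor. These spans are thus $\K$-subspaces, and $\Sigma$ is contained in a tube congruent to some $T_{k}$.

Let $\K=\mathbb{O}$. A non-zero eigenspace of $A_{\HH}$ in $\HH\cong\mathbb{O}$ is invariant under all right multiplications, so it is the whole space. Thus $A_{\V}=\alpha$ and $A_{\HH}=\beta$ are scalars. By minimality and (\ref{const}),
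$$
7\alpha+8\beta=0,\qquad 7\alpha^{2}+8\beta^{2}=8.
$$
After a change of sign of $\nu$, if necessary, we have $\beta=\cot r$ and $\alpha=2\cot2r$, where $r=\arctan\sqrt{15/7}$. By (\ref{rules}) and (\ref{dnu}), the derivatives of $(P,\nu,Q)$ along $\xi\in\V$ and along $e\in\HH$ are, respectively,
$$
(\xi,\ \alpha\xi,\ -\xi),\qquad (e,\ \beta e+2e\circ\nu,\ 2\beta\,e\circ\nu).
$$
It follows from (\ref{orbit}) that the point
$$
e^{-r\Omega}P=\cos^{2}r\,P-\sin r\cos r\,\nu+\sin^{2}r\,Q
$$
has zero derivative on $\Sigma$. So $\Sigma$ lies in the geodesic sphere of radius $r$ around a fixed point, and this sphere is congruent to $T_{0}$.

In all cases we may assume that $\Sigma$ lies in $T_{k}$. The tube is simply connected, since it is either a sphere or a quotient of $S^{p}\times S^{q}$, $p,q\geq3$, by a free action of a connected group. If $\Sigma$ is compact and immersed, it covers $T_{k}$ and hence coincides with it. If $\Sigma$ is embedded, it is open and closed in the complement of the singular set in $T_{k}$. This complement is connected and dense, so $\overline{\Sigma}=T_{k}$. The implication 1) $\to$ 2) is proved.

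For the converse, note that removing a closed set of zero $(m-2)$-dimensional measure does not change the index of $T_{k}$, as the functions $\chi_{l}$ from Lemma \ref{cut} show. For $\K=\mathbb{C}$ or $\mathbb{H}$, functions on $T_{k}$ are the functions on (\ref{cliff}) invariant under unit scalars, and $L$ becomes $\Delta+2\ell$. The eigenvalues of $-\Delta$ on (\ref{cliff}) are
$$
\frac{\ell}{p}\,i(i+p-1)+\frac{\ell}{q}\,j(j+q-1),\qquad i,j\geq0.
$$
Those below $2\ell$ belong to constants and to linear functions. Linear functions are odd, so they are not invariant, and the index is one.

For $\K=\mathbb{O}$ a hypersurface of index one exists by Lemma \ref{zhou}. By the first part of the proof its closure is congruent to $T_{0}$, and also to $T_{1}$. So these tubes have index one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{width}]
By Lemma \ref{zhou} and Theorem \ref{main} the width is the volume of one of the tubes. By the same lemma it does not exceed the volume of any compact embedded minimal hypersurface without boundary. Hence $\mathbf{W}(M)=\min_{k}|T_{k}|$.

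The volume of the tube of radius $r\in(0,\pi/2)$ around $\K P^{k}$ is proportional to $\cos^{p}r\sin^{q}r$, and its integral with respect to $r$ is $|M|$. This shows that $|T_{k}|$ is given by the right side of (\ref{W}) for every $k$. The sum $p+q$ does not depend on $k$, so it remains to minimize $\varphi(p)+\varphi(q)$, where
$$
\varphi(p)=\frac{p}{2}\log p-\log\Gamma\left(\frac{p+1}{2}\right).
$$
We have
$$
\varphi''(p)=\frac{1}{2p}-\sum_{j=0}^{\infty}\frac{1}{(p+2j+1)^{2}}
>\frac{1}{2p}-\sum_{j=0}^{\infty}\frac{1}{(p+2j)(p+2j+2)}=0.
$$
Therefore the minimum is attained when $|p-q|=d\,|2k+1-n|$ is smallest, that is, for $k=\lfloor(n-1)/2\rfloor$ and for the congruent tube $T_{n-1-k}$.
\end{proof}

\end{document}
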